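\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\en}{\mathfrak e}
\newcommand{\scal}{\operatorname{Scal}}
\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\setcounter{tocdepth}{1}
\title{Scalar curvature of continuous metrics via small balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a continuous Riemannian metric on a closed manifold whose small balls have at most the volume allowed by a scalar curvature bound $\kappa$ is a uniform limit of smooth metrics with scalar curvature at least $\kappa$. No derivative of the metric and no modulus of continuity are assumed. This proves the uniform version of Gromov's smoothing conjecture for volumic scalar curvature, in every dimension. In particular, a manifold carries a continuous metric of positive volumic scalar curvature only if it carries a smooth metric of positive scalar curvature.
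\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The scalar curvature of a smooth $n$-dimensional Riemannian manifold can be read off from its distance function. Classically, it is the limit as $r\to0$ of
\[
\sigma_r(x):=\frac{6(n+2)}{r^2}\left(1-\frac{\vol B_r(x)}{\vol B_r^{\R^n}}\right).
\]
Veronelli \cite{Ve} found a second formula, with the $(n+1)$-extent of a ball in place of its volume, and proposed using such formulas as definitions on singular spaces. Kapovitch, Lytchak and Petrunin \cite{KLP} studied $\sigma_r\,d\vol$ as a substitute for a scalar curvature measure. The basic question about any definition of this kind is whether a lower bound has the consequences that it has for smooth metrics.

Gromov \cite{Gr2,Gr3} asked this for continuous Riemannian metrics. He defined lower bounds on the \emph{volumic scalar curvature} by comparing the volumes of small balls with those in a smooth model. When all balls below a fixed radius are compared, as in \cite{De}, the bound $\kappa$ implies
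\begin{equation}\label{eq_unif}
\liminf_{r\to0}\ \inf_{x}\ \sigma_r(x)\geq\kappa .
\end{equation}
Gromov conjectured that metrics with such a bound can be approximated by smooth metrics with the corresponding bound on $\scal$. Positivity of the two curvatures would then impose the same topological restrictions. We prove this under a hypothesis weaker than \eqref{eq_unif}.

\begin{theorem}\label{th_main}
Let $g$ be a continuous Riemannian metric on a closed connected manifold $M$ of dimension $n\geq2$, and let $\kappa\in\R$. Suppose that
\begin{itemize}
\item[(i)] $\sigma_r(x)$ is bounded from below, uniformly for $x\in M$ and $0<r\le1$;
\item[(ii)] $\liminf_{r\to0}\sigma_r(x)\geq\kappa$ for almost every $x\in M$.
\end{itemize}
Then there is a smooth Ricci--DeTurck flow $\tilde g(t)$, $0<t\le T$, such that $\tilde g(t)\to g$ uniformly as $t\to0$ and
\[
\scal_{\tilde g(t)}\geq\kappa\qquad\text{for all }t\in(0,T].
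\]
\end{theorem}

\begin{corollary}\label{coro_main}
Let $(M,g)$ and $\kappa$ be as in Theorem \ref{th_main}.
\begin{enumerate}
\item If $\kappa>0$, then $M$ carries a smooth metric of positive scalar curvature.
\item If $\kappa=0$ and $M$ carries no such metric, then $(M,d_g)$ is isometric to a smooth Ricci-flat manifold.
\end{enumerate}
In particular, if all sufficiently small balls of a continuous metric on the $n$-torus have at most Euclidean volume, then the torus is isometric to a flat one.
\end{corollary}

Gromov \cite{Gr1} and Bamler \cite{Ba} showed that lower bounds on $\scal$ pass to smooth uniform limits, and Burkhardt-Guim \cite{BG} characterized the continuous limits by means of the Ricci flow. Theorem \ref{th_main} places the volumic condition within that theory. The closest earlier work known to us is by Wang and Wang \cite{WW}, who compare small ball volumes with distributional scalar curvature for $C^1$ metrics. See \cite{De} for the volumic condition combined with a curvature-dimension condition, \cite{LS} for surfaces, and \cite{FGP} and the introduction of \cite{MY} for other weak notions.

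For a metric that is merely continuous there is no expansion of $\vol B_r(x)$ in powers of $r$. Oscillations of $g$ at any scale contribute quadratic terms which may be far larger than $r^2$, so these terms must be shown to have a sign. The proof has three parts.
\begin{itemize}
\item In suitable coordinates, oscillation increases the average volume by a definite amount (Proposition \ref{prop_vol}). We obtain this from the eikonal equation. The model is the theorem of Burago and Ivanov \cite{BI} on the asymptotic volume of tori.
\item Part of the oscillation of $g$ may be due to the coordinates alone. We measure the rest by a strain energy borrowed from non-Euclidean elasticity \cite{LP}, and we construct good coordinates with the rigidity theorem of Friesecke, James and M\"uller \cite{FJM} (Proposition \ref{prop_gauge}).
\item At time $R^2$, the scalar curvature of the Ricci flow is then essentially at least $\kappa$, minus the strain at scale $R$, plus the sum of the strains at many smaller scales (Proposition \ref{prop_loc}). At some scale the sum wins, and Perelman's monotonicity formula \cite{Pe} carries the resulting bound to later times.
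\end{itemize}

Our proof needs the uniform bound (i). We do not settle the version of the conjecture in which the admissible radii depend arbitrarily on the center, nor the analogous question for the extent.

Sections \ref{sect_vol} and \ref{sect_gauge} deal with almost Euclidean metrics on $\R^n$. Section \ref{sect_flow} relates them to the Ricci flow, and Section \ref{sect_proof} contains the proofs of the theorem and the corollary.

\section{Gaussian volume of almost Euclidean metrics}\label{sect_vol}

Instead of volumes of balls we use their Gaussian average (compare \cite{FHS}),
\[
Z_r(x):=(2\pi r^2)^{-n/2}\int e^{-d(x,y)^2/2r^2}\,d\vol(y).
\]
In this section and the next, $r\in(0,1]$. Positive constants $c,C$ depend only on $n$, while $C_r$ may also depend on $r$. We write $P_t=e^{t\Delta}$ for the Euclidean heat semigroup and set
\[
\omega(x):=(1+|x|)^{-n-5},\qquad \omega_s(x):=s^{-n}\omega(x/s).
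\]
Given $z\in\R^n$ with $|z|\le1$, let $G$ be the heat kernel at time $1$ centered at $z$, and let $\theta:=\sqrt G$. Then $\theta$ and its first two derivatives are bounded by $C\omega$. For a field $f$ of symmetric matrices, with unitary Fourier transform $\hat f$, put
\[
\|f\|_r^2:=\int\frac{|\xi|^2|\hat f(\xi)|^2}{1+r^2|\xi|^2}\,d\xi,\qquad
[f]_r^2:=\int\frac{|\hat f(\xi)\xi|^2}{1+r^2|\xi|^2}\,d\xi .
\]
The second quantity measures $\dv f$. Finally, $S(h):=\partial_i\partial_jh_{ij}-\Delta\tr h$ is the linearized scalar curvature.

\begin{proposition}\label{prop_vol}
Let $g=I+h$ be a metric on $\R^n$, with $h$ smooth and compactly supported, $|h|\le\lambda$ and $\int\omega|h|^2\le\delta^2$. If $\lambda\le cr^2$, then
\[
\frac6{r^2}\int G\,(Z_r-1)\,dx\ \geq\ -3\int_0^1s^2\big(P_{1+s^2r^2/2}S(h)\big)(z)\,ds+c\|\theta h\|_r^2-C[\theta h]_r^2-C\delta^2 .
\]
\end{proposition}

\begin{proof}
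Write $A:=\|\theta h\|_r$ and $D:=[\theta h]_r$. Let $\E$ denote the expectation over $v\in\R^n$ with respect to the standard Gaussian density $\gamma$. For a field $f$ set
\[
f_v(x):=f(x+rv),\qquad \bar f_v:=\int_0^1f_{sv}\,ds .
\]
The second operation has multiplier $\phi(r\xi\cdot v)$, where $\phi(a):=\int_0^1e^{isa}ds$. The function $m(\xi):=1-\E|\phi(\xi\cdot v)|^2$ is comparable to $\min(|\xi|^2,1)$.

Define $H$ by $\hat H=\Pi\,\widehat{\theta h}\,\Pi$, where $\Pi$ is the orthogonal projection onto $\xi^\perp$. Then
\begin{equation}\label{eq_H}
\dv H=0,\qquad\|H\|_r\le A,\qquad\|\theta h-H\|_r\le2D,
\end{equation}
and $J:=\int m(r\xi)|\hat H|^2d\xi$ is comparable to $r^2\|H\|_r^2$.

\medskip\noindent\emph{Step 1: a pointwise inequality.}
Fix $x$ and put
\[
\psi(v):=\frac{d(x,x+rv)^2}{2r^2}-\frac{|v|^2}2,\qquad e(v):=\nabla\psi(v)-h_vv .
\]
The function $\psi$ is locally Lipschitz and $|\psi|\le\lambda|v|^2/2$. Let $|\cdot|_*$ be the norm given by $(I+h_v)^{-1}$. The eikonal equation $|v+\nabla\psi|_*^2=|v|^2+2\psi$ holds almost everywhere, and it can be rewritten as
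\[
v\cdot\nabla\psi-\psi=\tfrac12h_v(v,v)-\tfrac12|e|_*^2 .
\]
Integrating along rays gives, for almost every $v$,
\begin{equation}\label{eq_ray}
\psi(v)=\tfrac12\bar h_v(v,v)-q(v),\qquad q(v):=\frac12\int_0^1|e(sv)|_*^2\,\frac{ds}{s^2}.
\end{equation}
In particular, $q$ has a locally Lipschitz representative and $0\le q\le\lambda|v|^2$.

Now $Z_r(x)=\E\,e^{a+q}$, with $a:=\frac12\log\det(I+h_v)-\frac12\bar h_v(v,v)$. We have
\[
e^{a+q}\ \ge\ 1+a+\tfrac12a^2-\tfrac16|a|^3+(1-|a|)q,\qquad |a|q\le\tfrac1{10}q+C\lambda|v|^2a^2 .
\]
Set $T_vh:=\tr h_v-\bar h_v(v,v)$ and expand the logarithm. The remainders are bounded by $C\lambda(1+|v|)^6\big(|h_v|^2+\int_0^1|h_{sv}|^2ds\big)$. Hence
\begin{equation}\label{eq_step1}
\int G(Z_r-1)\ \ge\ \int G\,\E\Big(\tfrac12T_vh+\tfrac18(T_vh)^2-\tfrac14|h_v|^2+\tfrac9{10}q\Big)-C\lambda\delta^2 .
\end{equation}

\medskip\noindent\emph{Step 2: the linear term.}
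With $b=r|\xi|$, the Fourier transform of $\E\,T_vh$ is
\[
\tr(\Pi\hat h\Pi)\Big(e^{-b^2/2}-\int_0^1e^{-s^2b^2/2}ds\Big)=-b^2\tr(\Pi\hat h\Pi)\int_0^1s^2e^{-s^2b^2/2}ds .
\]
Since $\widehat{S(h)}=|\xi|^2\tr(\Pi\hat h\Pi)$, we obtain
\begin{equation}\label{eq_step2}
\frac12\int G\,\E\,T_vh=-\frac{r^2}2\int_0^1s^2\big(P_{1+s^2r^2/2}S(h)\big)(z)\,ds .
\end{equation}

\medskip\noindent\emph{Step 3: the explicit quadratic terms.}
We first move the weight inside. On the one hand,
\[
\int G\,\E|h_v|^2=\int(P_{r^2/2}G)|h|^2=\int|\theta h|^2+O(r^2\delta^2).
\]
On the other hand, Taylor's formula for $\theta$ gives
\[
\theta\,T_vh=T_v(\theta h)-rT'_v(\nabla\theta\otimes h)+\text{remainder}.
\]
Here $T_v'$ is obtained from $T_v$ by contracting $\nabla\theta$ with the displacement $v$ or $sv$, and the remainder has $L^2(dx)$ norm at most $Cr^2\delta(1+|v|)^C$. The multiplier of $\E\,T_v^*T_v'$ is a bounded Lipschitz function of $r\xi$. It is odd, by the symmetry $v\mapsto-v$. So it is $O(\min(r|\xi|,1))$, and the cross term in the square is $O(r^2A\delta)$. Therefore
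\[
\int G\,\E\Big(\tfrac18(T_vh)^2-\tfrac14|h_v|^2\Big)=\int\mathcal Q_{r\xi}(\widehat{\theta h})\,d\xi+O\big(r^2\delta(A+\delta)\big),
\]
where
\[
\mathcal Q_\xi(F):=\tfrac18\E\big|e^{i\xi\cdot v}\tr F-\phi(\xi\cdot v)F(v,v)\big|^2-\tfrac14|F|^2 .
\]
The variable $F(v,v)$ has mean $\tr F$ and variance $2|F|^2$, so $\mathcal Q_0=0$. As $\mathcal Q_\xi$ is smooth, bounded and even in $\xi$, it is $O(\min(|\xi|^2,1))$. By \eqref{eq_H}, replacing $\theta h$ by $H$ costs $O(r^2AD)$. If $F\xi=0$, then $F(v,v)$ is independent of $\xi\cdot v$, and so $\mathcal Q_\xi(F)\ge-\frac14m(\xi)|F|^2$. Thus
\begin{equation}\label{eq_step3}
\int G\,\E\Big(\tfrac18(T_vh)^2-\tfrac14|h_v|^2\Big)\ \ge\ -\tfrac14J-Cr^2\big(A(D+\delta)+\delta^2\big).
\end{equation}

\medskip\noindent\emph{Step 4: the gain.}
Let $W(v):=\int_0^1\gamma(v/s)s^{-n-2}ds$, so that $\int WF\,dv=\E\int_0^1F(sv)s^{-2}ds$. Put $\Lambda_vf:=\bar f_v-f_v$. Then $\|\Lambda_vf\|_{L^2}\le Cr(1+|v|)\|f\|_r$. We test $e$ against the vector field
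\[
B(x,v):=(\Lambda_vH)(x)\,v .
\]
Since $\dv H=0$, we have $\dv_xB=0$ and $\dv_vB=\tr\Lambda_vH$. Moreover $\iint W|B|^2=J$. This follows from Plancherel's theorem, the independence of $\hat H(\xi)v$ and $\xi\cdot v$, and the identity
\[
\int_0^1\Big|F(s)-\frac1s\int_0^sF\Big|^2ds=\int_0^1|F|^2-\Big|\int_0^1F\Big|^2 .
\]
Because $\int W|v|^2(1+|v|)^2<\infty$, there is $\chi\in C_c^\infty(\R^n\setminus\{0\})$, depending only on $n$, with $0\le\chi\le1$ and $\iint W\chi|B|^2\ge\frac{99}{100}J$. Young's inequality gives
\[
\int G\,\E q=\frac12\iint W\theta^2|e|_*^2\ \ge\ \iint W\chi\,\theta e\cdot B-\frac{1+\lambda}2\iint W\chi|B|^2 .
\]
Differentiating \eqref{eq_ray}, we find
\[
e=(\Lambda_vh)v+r\nabla_x\beta-\nabla_vq,\qquad\beta:=\frac12\int_0^1s\,h_{sv}(v,v)\,ds .
\]
We estimate the three contributions to $\iint W\chi\,\theta e\cdot B$.

For $v\in\operatorname{supp}\chi$, the $L^2(dx)$ norm of $\theta\Lambda_vh-\Lambda_vH$ is at most $Cr(\delta+D)$. So the first contribution is at least $\iint W\chi|B|^2-Cr^2A(D+\delta)$.

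Since $\dv_xB=0$, the second equals $-r\iint W\chi\beta\,\nabla\theta\cdot B$, which is $O(r^2A\delta)$.

On $\operatorname{supp}\chi$ we have $\gamma\ge c$ and $q\le C\lambda$. So the third equals
\[
\iint\theta q\dv_v(W\chi B)\ \ge\ -C\iint_{v\in\operatorname{supp}\chi}\theta q\,|\Lambda_vH|\ \ge\ -\frac1{100}\int G\,\E q-C\lambda J .
\]

For small $\lambda$ these estimates yield
\begin{equation}\label{eq_step4}
\int G\,\E q\ \ge\ \tfrac9{20}J-Cr^2A(D+\delta).
\end{equation}
Insert \eqref{eq_step2}, \eqref{eq_step3} and \eqref{eq_step4} in \eqref{eq_step1}. The coefficient of $J$ is $\frac9{10}\cdot\frac9{20}-\frac14>0$, and $J\ge cr^2A^2-Cr^2D^2$ by \eqref{eq_H}. Young's inequality absorbs the term $A(D+\delta)$ and concludes the proof.
\end{proof}

\section{Coordinates of almost minimal strain}\label{sect_gauge}

Let $g$ be a smooth metric on $\R^n$, equal to $I$ outside a compact set, with $|g-I|\le\e$. The \emph{strain} of a smooth map $u$ with values in $\R^n$ is
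\[
\operatorname{st}u:=\dist\big(du\,g^{-1/2},SO(n)\big).
\]
If $u$ is a diffeomorphism of small strain and $u_*g=I+h$, then $|h|\circ u$ is comparable to $\operatorname{st}u$. We will use the theorem of \cite{FJM}: for every ball $B$ and every $u\in W^{1,2}(B,\R^n)$ there is $Q\in SO(n)$ such that
\begin{equation}\label{eq_FJM}
\int_B|du-Q|^2\le C\int_B\dist^2(du,SO(n)).
\end{equation}

Let $B_L$ denote the Euclidean ball of radius $L$ centered at $0$. In the next two statements we assume that
\begin{equation}\label{eq_delta}
\delta^2\ge L^{-5},\qquad\int_{B_L}\omega\,(\operatorname{st}u_0)^2\le\delta^2\quad\text{for some smooth }u_0:B_L\to\R^n .
\end{equation}
Let $\mathcal U(\lambda)$ be the set of smooth diffeomorphisms of $\R^n$ which equal the identity outside $B_L$ and have strain at most $\lambda$ everywhere. Put $\mathcal J(u):=\int\omega\,(\operatorname{st}u)^2$.

\begin{lemma}\label{lem_trunc}
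If $C\max(\e,\delta)\le\lambda\le1/C$, there is $u\in\mathcal U(C\lambda)$ with $\mathcal J(u)\le C\delta^2$.
\end{lemma}

\begin{proof}
Let $a>0$ be a small dimensional constant, and define $\ell$ by $\delta^2\ell^5=a\lambda^2$. We may assume that $\e^2\le a\lambda^2$ and $1\le\ell\le L/4$. For $1\le s\le\ell$, the mean of $(\operatorname{st}u_0)^2$ on $B_s$ is at most $C\delta^2s^5\le Ca\lambda^2$. By \eqref{eq_FJM} and the Poincar\'e inequality, after composing $u_0$ with a rigid motion, the mean of $|du_0-I|^2+\ell^{-2}|u_0-\mathrm{id}|^2$ on $B_\ell$ is at most $Ca\lambda^2$.

Use a cutoff to interpolate between $u_0$ on $B_{\ell/2}$ and the identity outside $B_\ell$. The resulting map $u_1$ satisfies
\[
\mathcal J(u_1)\le\delta^2+C\ell^{-5}a\lambda^2\le C\delta^2,
\]
and the mean of $(\operatorname{st}u_1)^2$ on $B_s$ is at most $Ca\lambda^2$ for all $s\geq1$.

Call a ball $B(y,s)$ \emph{bad} if the mean of $(\operatorname{st}u_1)^2$ on it exceeds $\lambda^2$. If $a$ is small, the last bound forces $s\le(1+|y|)/100$. Every bad ball also meets $B_\ell$. Define
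\[
\rho_0(x):=\sup\{(2s-|x-y|)_+:\ B(y,s)\text{ is bad}\},
\]
with $\rho_0=0$ if there is no bad ball. This function is $1$-Lipschitz and supported in $B_{2\ell}$. The values of $\omega$ on the tenfold dilate of a bad ball are comparable, so Vitali's covering lemma gives
\begin{equation}\label{eq_bad}
\int_{\{\rho_0>0\}}\omega\le C\lambda^{-2}\mathcal J(u_1).
\end{equation}

For small $\tau>0$ choose a smooth $\rho$ with $\rho_0<\rho\le\rho_0+\tau$ and $|\nabla\rho|\le2$. Let $\eta$ be a radial mollifier supported in the unit ball, and set
\[
u(x):=\int u_1(x+\rho(x)w)\,\eta(w)\,dw .
\]
Then
\[
du(x)=\int du_1(x+\rho w)\,(I+w\otimes\nabla\rho)\,\eta(w)\,dw .
\]
The ball $B(x,\rho(x))$ is not bad, since otherwise $\rho_0(x)\geq2\rho(x)$. By \eqref{eq_FJM} and $\int w\,\eta(w)\,dw=0$, the matrix $du(x)$ is within $C\lambda$ of a rotation. Also $u$ is the identity outside $B_{3\ell}$. Being a proper local diffeomorphism of $\R^n$, it is a diffeomorphism, so $u\in\mathcal U(C\lambda)$. As $\tau\to0$, $du\to du_1$ uniformly on $\{\rho_0=0\}$. Together with \eqref{eq_bad} this bounds $\mathcal J(u)$.
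\end{proof}

\begin{proposition}\label{prop_gauge}
Given $r\in(0,1]$ and $\lambda_*>0$, there is $\e_*>0$ with the following property. If $\e,\delta\le\e_*$ and \eqref{eq_delta} holds, then there is $u\in\mathcal U(\lambda_*)$ such that, in the coordinates $p=u-u(0)$, the metric $g=I+h$ satisfies
\[
|h|\le\lambda_*,\qquad\int\omega|h|^2dp\le C\delta^2,\qquad[\theta h]_r\le C\delta .
\]
The last bound holds for every choice of the center $z$ of $\theta$ with $|z|\le 1$.
\end{proposition}

\begin{proof}
Let $K$ be large, depending on $n$, $r$ and $\lambda_*$. The function $\mu(\lambda):=\inf_{\mathcal U(\lambda)}\mathcal J$ is nonincreasing. By Lemma \ref{lem_trunc} it is at most $C\delta^2$ at $\lambda_0:=C\max(\e,\delta)$. Hence for some $\lambda=K^i\lambda_0$ with $i\le CK$ we have $\mu(\lambda)-\mu(K\lambda)\le\delta^2/K$. If $\e_*$ is small, then $K\lambda\le1/K$. Choose $u\in\mathcal U(\lambda)$ with
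\[
\mathcal J(u)\le\mu(K\lambda)+2\delta^2/K .
\]
The first two assertions follow, because $u$ is $(1+C\lambda)$-bi-Lipschitz.

We now work in the coordinates $p$. Let $\tilde\omega$ be the original weight expressed in them. It is comparable to $\omega$, and $|\nabla\tilde\omega|\le C\tilde\omega$. Let $X$ be a smooth vector field supported in $\{|p|\le3L/4\}$ with $|\nabla X|\le cK\lambda$. Composing $u$ with $\mathrm{id}\pm X$ gives elements of $\mathcal U(K\lambda)$, whose squared strain is
\[
\big|\pm\operatorname{sym}\nabla X-\tfrac12h\big|^2+O\big((|h|+|\nabla X|)^3\big).
\]
The Jacobian of $u$ is $1+O(\lambda)$. So the almost minimality of $u$ gives
\begin{equation}\label{eq_EL}
\Big|\int\tilde\omega\,h:\nabla X\Big|\le C\int\tilde\omega|\nabla X|^2+C\delta^2/K .
\end{equation}

Let $D:=[\theta h]_r$, and solve $(1-r^2\Delta)Y=-\dv(\theta h)$. Then
\[
D^2=\int\theta h:\nabla Y=\int|Y|^2+r^2|\nabla Y|^2 .
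\]
The Calder\'on--Zygmund estimate gives $\|Y\|_{W^{1,4}}^4\le C_r\|\theta h\|_{L^4}^4\le C_r\lambda^2\delta^2$. Put $X_0:=\zeta\theta\tilde\omega^{-1}Y$, where $\zeta$ is a cutoff equal to $1$ for $|p|\le L/4$ and supported in $\{|p|<L/2\}$. As $L\ge\e_*^{-2/5}$ is large, the Gaussian tail of $\theta$ is negligible, and
\[
\int\tilde\omega\,h:\nabla X_0\ge D^2-C\delta D,\quad\int\tilde\omega|\nabla X_0|^2\le Cr^{-2}D^2,\quad\int|\nabla X_0|^4\le C_r\lambda^2\delta^2 .
\]

Lipschitz truncation with zero boundary values \cite{DMS} produces, for any $b>0$, a field $X$ supported in $\{|p|\le L/2\}$ with $|\nabla X|\le b$ and
\[
\int|\nabla X-\nabla X_0|^2\le Cb^{-2}\int|\nabla X_0|^4 .
\]
Take $b=cK\lambda$, so that the right side is at most $C_r\delta^2/K^2$. After mollifying, we may apply \eqref{eq_EL} to $tX$ for $0<t\le1$. This gives
\[
t(D^2-C\delta D)\le Ct^2r^{-2}D^2+C_r\delta^2/K .
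\]
Choosing $t=cr^2$, and then $K$ large, we get $D\le C\delta$.
\end{proof}

The last lemma of this section shows that the gain in Proposition \ref{prop_vol} controls the sum of the strains at the intermediate scales. It is a variant of Dorronsoro's inequality \cite{Do}. Define
\[
\mathcal E_s(y):=\inf_u\int\omega_s(p-y)\,(\operatorname{st}u)^2\,dp,
\]
where $u$ ranges over smooth maps equal to the identity outside $B(y,1)$.

\begin{lemma}\label{lem_scales}
Let $r=2^{-N}$ and $g=I+h$, with $|h|\le\lambda$ and $\int\omega|h|^2\le\delta^2$. If $\lambda$ is small in terms of $n$ and $N$, then
\[
\sum_{l=1}^N4^l\int_{B_2}\mathcal E_{2^{-l}}(y)\,dy\le C\|\theta h\|_r^2+C\delta^2 .
\]
\end{lemma}

\begin{proof}
Let $h'=\zeta h$, where $\zeta$ is a cutoff equal to $1$ on $B_3$ and supported in $B_4$. The function $|\xi|(1+r^2|\xi|^2)^{-1/2}$ is $1$-Lipschitz, and the Fourier transform of $\zeta/\theta$ decays rapidly. Hence $\|h'\|_r\le C(\|\theta h\|_r+\delta)$.

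Fix $s=2^{-l}$ and $y\in B_2$, and write $w=p-y$. Let $\ell_y(w)$ be the first order Taylor polynomial at $y$ of the mollification of $h'$ by $\eta$ at scale $s$. Let $a(y)^2\le\lambda^2$ be the mean of $|h|^2$ on $B(y,s)$. The vector field
\[
X_i(w):=\tfrac12\ell_{ij}(0)w_j+\tfrac14(\partial_j\ell_{ik}+\partial_k\ell_{ij}-\partial_i\ell_{jk})w_jw_k,\qquad \ell=\ell_y,
\]
satisfies $2\operatorname{sym}\nabla X=\ell_y$ and $|\nabla X|\le Ca(1+|w|/s)$. Cut it off between $|w|=1/2$ and $|w|=1$, and let $u=\mathrm{id}+X$.

For $|w|\le1/2$ we have $\operatorname{st}u\le C|h'(y+w)-\ell_y(w)|+C_r\lambda(|h|+a)$. For $|w|>1/2$ we have $\operatorname{st}u\le C(|h|+a/s)$ and $\omega_s(w)\le Cs^5\omega(w)$. Furthermore,
\[
\int\omega_s(w)\,\big|e^{i\xi\cdot w}-\hat\eta(s\xi)(1+i\xi\cdot w)\big|^2dw\le C\min(s^4|\xi|^4,1),
\]
where $\hat\eta$ is normalized by $\hat\eta(0)=1$. Here we use that $\omega$ has finite fourth moments. Plancherel's theorem in $y$ now gives
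\[
\int_{B_2}\mathcal E_s\le C\int\min(s^4|\xi|^4,1)\,|\widehat{h'}|^2d\xi+C_r\lambda^2\delta^2+Cs^3\delta^2 .
\]
Multiply by $s^{-2}$ and sum over $l$, using $\sum_ls^{-2}\min(s^4|\xi|^4,1)\le C\min(|\xi|^2,r^{-2})$.
\end{proof}

\section{Small balls and the Ricci flow}\label{sect_flow}

We return to the setting of Theorem \ref{th_main}, and assume for now that $M$ is oriented. From here on, $c$ and $C$ may depend on $(M,g)$.

We need the following result of Simon \cite{Si}; see also \cite{KL,BG}. There is $\e_n>0$ such that, if $\hat g$ and $g'$ are smooth and $|g'-\hat g|\le\e\le\e_n$, then the Ricci--DeTurck flow $\tilde g(t)$ with background $\hat g$ and initial value $g'$ exists on an interval $[0,T]$ and satisfies
\begin{equation}\label{eq_simon}
t^{m/2}\,|\hat\nabla^m(\tilde g(t)-\hat g)|\le C(n)\sqrt\e,\qquad0\le m\le10 .
\end{equation}
Here $T$ depends only on $n$, $\e$ and bounds for the curvature of $\hat g$ and its derivatives. Higher derivatives are bounded in terms of $\hat g$ and $t$. (The factor $\sqrt\e$ comes from interpolation with the $C^0$ estimate.) The flow $\tilde g(t)$ is the push-forward of the Ricci flow of $g'$ by the diffeomorphisms generated by the DeTurck vector field, which is bounded by $C|\hat\nabla\tilde g|$.

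Choose smooth metrics $g_j\to g$ uniformly, all close to one background. Along a subsequence, their Ricci--DeTurck flows converge smoothly on $M\times(0,T]$ to a flow $\tilde g(t)$, and $\tilde g(t)\to g$ uniformly as $t\to0$ \cite{Si}. This will be the flow in Theorem \ref{th_main}.

Let $g_j(t)$ be the Ricci flow of $g_j$. We usually omit $j$, and write $d\vol_t$ for the volume of $g_j(t)$. Distances, balls and $Z_r$ refer to $g_j=g_j(0)$. The symbol $o(1)$ denotes a quantity tending to zero with the scale, uniformly in $j$ and in the point. For every $\e$, finitely many backgrounds suffice to approximate all the $g_j$ within $\e$. So \eqref{eq_simon} implies
\begin{equation}\label{eq_small}
t^{1+m/2}|\nabla^m\Rm|=o(1)\qquad(m\le6).
\end{equation}
It also provides diffeomorphisms $\Phi_t$ with
\begin{equation}\label{eq_Phi}
|(\Phi_t)_*g_j(t)-g_j|=o(1),\qquad d(\Phi_t(x),x)=o(\sqrt t).
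\end{equation}

The strain of a map $u:M\to\R^n$ is defined by means of oriented $g_j$-orthonormal frames. Regard $\omega_R$ as a function of the distance, and set
\[
\en(x,R):=R^4+\inf_{u\in C^\infty(M,\R^n)}\int_M\omega_R(d(x,y))\,(\operatorname{st}u)^2\,d\vol_0(y).
\]
Testing with charts shows that $\en=o(1)$. Clearly $\en(x,R)\le C\en(x',R)$ if $d(x,x')\le R$. Finally, put
\[
b_\rho:=\big(\kappa-6\rho^{-2}(1-Z_\rho)\big)_+ .
\]

\begin{proposition}\label{prop_loc}
There are $c,C>0$ with the following property. For every $N\ge1$ there is $R_N>0$ such that, for all $R\le R_N$, all $j$ and all $x\in M$,
\begin{equation}\label{eq_curv}
|\Rm|(x,t)+R|\nabla\Rm|(x,t)\le CR^{-2}\en(x,R)^{1/2}\qquad(R^2\le t\le2R^2).
\end{equation}
Moreover, with $\rho=2^{-N}R$ and $R_l=2^{-l}R$,
\begin{align}\label{eq_key}
3\int_0^1s^2\scal\big(x,R^2+\tfrac12s^2\rho^2\big)\,ds\ \ge\ &\kappa-C\int_M\omega_R(d(x,y))\,b_\rho(y)\,d\vol_0(y)\\
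&-C\,\frac{\en(x,R)}{R^2}+\frac c{R^n}\sum_{l=1}^N\int_{B_R(x)}\frac{\en(\cdot,R_l)}{R_l^2}\,d\vol_0 .\nonumber
\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1: coordinates.}
Take an oriented chart centered at $x$, from a fixed finite atlas followed by an affine map, in which $g(x)=I$ for the metric under consideration. Using a cutoff, choose a background $\hat g_x$ that equals $I$ on a ball of fixed radius in this chart and is $\e_n/2$-close to $g_j$ on $M$. This can be done with bounds on $\hat g_x$ that are uniform in $x$ and $j$.

Rescale lengths by $1/R$ and time by $1/R^2$. Put $r=2^{-N}$, $L=R^{-4/5}$ and $\delta^2=C\en(x,R)$. The rescaled metric is $o(1)$-close to $I$ on $B_{10L}$, since $LR\to0$. Cut it off to $I$ outside $B_{10L}$, leaving it unchanged on $B_{5L}$. Then \eqref{eq_delta} holds, because $L^{-5}=R^4$.

For small $R$, Proposition \ref{prop_gauge} provides coordinates $p$ in which the metric is $I+h$, with $|h|$ as small as required in Proposition \ref{prop_vol} and Lemma \ref{lem_scales}. The point $x$ is $p=0$. The map $u$ is the identity outside $B_L$, so it defines a diffeomorphism of $M$. Any error of size $C_re^{-L}$ is smaller than $\delta^2$ when $R$ is small.

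\medskip\noindent\emph{Step 2: the flow.}
Run the Ricci--DeTurck flow with background $\hat g_x$ from $u_*g_j$. By uniqueness of the Ricci flow, it is isometric to $g_j(t)$ at each time. On $\{|p|\le3L\}$ it has the form $I+k(t)$, with $k(0)=h$ and
\[
\partial_tk-\Delta k=\partial(k*\partial k)+\partial k*\partial k=:\mathcal N .
\]
The products $*$ have coefficients depending smoothly on $k$. After decreasing $\e_n$, we may assume by \eqref{eq_simon} that $|k|$ and $\sqrt t\,|\partial k|$ are smaller than any given dimensional constant.

Multiply the equation by $\omega\zeta^2k$, where $\zeta$ is a cutoff between radii $2L$ and $3L$, and integrate by parts. Since $|\nabla\omega|\le C\omega$ and the cutoff terms are $O(L^{-5})$, Gronwall's lemma gives
\begin{equation}\label{eq_energy}
\sup_{t\le2}\int_{|p|\le2L}\omega|k|^2+\int_0^2\!\!\int_{|p|\le2L}\omega|\partial k|^2\le C\delta^2 .
\end{equation}
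For $t\ge1/4$, by \eqref{eq_simon}, $k$ solves a homogeneous linear parabolic system whose coefficients are bounded together with their derivatives. Interior estimates and \eqref{eq_energy} give
\begin{equation}\label{eq_point}
|\partial^mk(p,t)|^2\le C\delta^2/\omega(p)\qquad(m\le4,\ |p|\le L,\ \tfrac12\le t\le2).
\end{equation}

Apply Duhamel's formula to $k$, cut off between radii $L/2$ and $L$. At points $|p|\le2$ and times $t\in[1,2]$, the cutoff terms are $O(e^{-L})$. For the contribution of $\mathcal N$ from times below $1/2$, put all outer derivatives on the heat kernel and use \eqref{eq_energy}. For later times, put the derivatives on $\mathcal N$ and use \eqref{eq_point}. We obtain
\[
|\partial^2(k(t)-P_th)|\le C\delta^2 .
\]
As $\scal_{I+k}=S(k)+O(|k||\partial^2k|+|\partial k|^2)$, it follows that
\[
\scal_{I+k(t)}(p)=(P_tS(h))(p)+O(\delta^2)\qquad(|p|\le2,\ 1\le t\le2).
\]

Let $z(t)$ be the position of $x$ under the DeTurck diffeomorphisms, and let $z:=z(1)$. Then $|z|\le1$, since $\sqrt t\,|\partial k|$ is small. For $t\in[1,2]$, \eqref{eq_point} shows that $|z(t)-z|\le C\delta$, and that the curvature and its gradient are $O(\delta)$ near $z$. This proves \eqref{eq_curv}, and also
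\begin{equation}\label{eq_scal}
R^2\scal(x,R^2t)=(P_tS(h))(z)+O(\delta^2)\qquad(1\le t\le2).
\end{equation}

\medskip\noindent\emph{Step 3: volumes.}
Apply Proposition \ref{prop_vol} with this center $z$. For $|p|\le L$, the function $Z_r$ of $I+h$ agrees up to $O(e^{-L})$ with $Z_\rho$ at the corresponding point of $M$. The region $|p|>L$ has $G$-measure $O(e^{-L})$, and $G\le C\omega$. So the left side in Proposition \ref{prop_vol} is at most
\[
-R^2\kappa+CR^2\int_M\omega_R(d(x,y))\,b_\rho(y)\,d\vol_0(y)+\delta^2 .
\]
On the right side we use \eqref{eq_scal} for the first term, the bound $[\theta h]_r\le C\delta$, and Lemma \ref{lem_scales} for $\|\theta h\|_r^2$.

It remains to compare $\mathcal E_s$ with $\en$. A point $y\in B_R(x)$ has $|p(y)|<2$. A competitor for $\mathcal E_s(p(y))$, multiplied by a cutoff at radius $L$ and scaled back, is a competitor for $\en(y,sR)$. Hence
\[
\en(y,sR)\le C\mathcal E_s(p(y))+C(s/L)^5+(sR)^4\le C\mathcal E_s(p(y))+Cs^4\delta^2 .
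\]
The errors $s^4\delta^2$, multiplied by $s^{-2}$, have sum at most $C\delta^2$. Dividing by $R^2$ gives \eqref{eq_key}.
\end{proof}

\section{Proof of the smoothing theorem}\label{sect_proof}

\begin{proof}[Proof (of Theorem \ref{th_main})]
If $M$ is not orientable, we lift $g$, the $g_j$ and the background to the orientation cover. The flow $\tilde g(t)$ then descends to $M$. So we may assume that $M$ is oriented.

\medskip\noindent\emph{Step 1: the hypothesis.}
Let $\bar b_\rho$ be the function $b_\rho$ computed with the limit metric $g$. By the layer cake formula, $6\rho^{-2}(1-Z_\rho(x))$ is the average of $\sigma_s(x)$ with respect to the probability measure proportional to $s^{n+3}e^{-s^2/2\rho^2}ds$. Since $M$ is compact, the bound (i) extends to all radii. So (i) gives $\bar b_\rho\le K$ for some constant $K$. By (ii) and Fatou's lemma, $\bar b_\rho\to0$ almost everywhere as $\rho\to0$, and therefore in $L^1$. For each fixed $\rho$, $b_\rho\to\bar b_\rho$ uniformly as $j\to\infty$.

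\medskip\noindent\emph{Step 2: a weight.}
Fix $t_0\in(0,T]$ and a smooth positive function $\varphi_0$ on $M$. Identify $g_j(t_0)$ with the corresponding Ricci--DeTurck metric. Let $\varphi=e^{-f}$ solve the conjugate heat equation
\[
-\partial_t\varphi=\Delta\varphi-\scal\,\varphi
\]
along $g_j(t)$, with $\varphi(t_0)$ proportional to $\varphi_0$ and $\int\varphi\,d\vol_t=1$. By \cite{Pe},
\[
\frac d{dt}\int(\scal+|\nabla f|^2)\varphi\,d\vol_t=2\int|\ric+\nabla^2f|^2\varphi\,d\vol_t\ge0 .
\]
Also $\frac d{dt}\int\scal\,\varphi\,d\vol_t=2\int|\ric|^2\varphi\,d\vol_t\geq0$. Hence the convex combination
\[
\mathcal F_N(t):=\int\big(\scal+4^{-N}|\nabla f|^2\big)\varphi\,d\vol_t
\]
is nondecreasing.

The weight varies slowly at small scales. Indeed, $-\partial_tf=\Delta f-|\nabla f|^2+\scal$. Bochner's formula, the maximum principle and \eqref{eq_small} show that $m(t):=\max|\nabla f|$ satisfies
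\[
-m'\le C\max|\Rm|\,m+\max|\nabla\scal|\le o(1)\,(m/t+t^{-3/2}).
\]
It follows that $\sqrt t\,|\nabla f|=o(1)$. Interior estimates at scale $\sqrt t$, applied to the equation for $df$, give $t|\nabla^2f|=o(1)$. Hence $t|\partial_tf|=o(1)$. With \eqref{eq_Phi} we conclude that, for fixed $N$ and small $R$,
\begin{equation}\label{eq_slow}
\varphi(x,t)\le2\varphi(y,t')\qquad\text{if }d(x,y)\le R\text{ and }t,t'\in[4^{-N}R^2,R^2].
\end{equation}

\medskip\noindent\emph{Step 3: the integrated inequality.}
Define
\[
E(R):=R^{-2}\int\en(\cdot,R)\,\varphi(\cdot,R^2)\,d\vol_{R^2}.
\]
We integrate \eqref{eq_key} against the probability measure $\nu:=\varphi(\cdot,R^2)\,d\vol_{R^2}$.

Consider first the left side. We have $\partial_t\scal=\Delta\scal+2|\ric|^2$. For $t\in[R^2,2R^2]$, the density of $d\vol_{R^2}$ with respect to $d\vol_t$ is $\exp\int_{R^2}^t\scal$. By \eqref{eq_curv} this density is bounded, and its gradient is at most $CR^{-1}\en(\cdot,R)^{1/2}$. Integrating by parts and using \eqref{eq_curv} again,
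\[
\frac d{dt}\int\scal(\cdot,t)\,d\nu\le C\int\Big(R^{-3}\en(\cdot,R)^{1/2}\,|\nabla f|(\cdot,R^2)+R^{-4}\en(\cdot,R)\Big)d\nu .
\]
The times occurring in \eqref{eq_key} exceed $R^2$ by at most $4^{-N}R^2$. By Young's inequality, the integral of the left side of \eqref{eq_key} is therefore at most $\mathcal F_N(R^2)+CE(R)$.

Next consider the sum on the right. By \eqref{eq_Phi}, the ball $B_R(y)$ has $g_j(R^2)$-volume at least $cR^n$. By Fubini's theorem and \eqref{eq_slow}, the $l$-th term contributes at least
\[
cR_l^{-2}\int\en(\cdot,R_l)\,\varphi(\cdot,R_l^2)\,d\vol_0 .
\]
This integrand changes by a bounded factor on balls of radius $R_l$. So \eqref{eq_Phi} allows us to replace $d\vol_0$ by $d\vol_{R_l^2}$, and the contribution is at least $cE(R_l)$.

Altogether, for all $R$ below a threshold independent of $j$,
\begin{equation}\label{eq_int}
\mathcal F_N(t_0)\ \ge\ \mathcal F_N(R^2)\ \ge\ \kappa-\beta(R)+c_1\sum_{l=1}^NE(2^{-l}R)-C_1E(R).
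\end{equation}
The constants $c_1,C_1$ do not depend on $N$. The term $\beta(R)$ comes from $b_\rho$, with $\rho=2^{-N}R$, and by \eqref{eq_Phi} it satisfies both
\begin{equation}\label{eq_beta}
\beta(R)\le C\sup b_\rho\qquad\text{and}\qquad\beta(R)\le C\sup\varphi(\cdot,R^2)\int b_\rho\,d\vol_0 .
\end{equation}

\medskip\noindent\emph{Step 4: choice of the scale.}
Fix $N\ge2C_1/c_1$, a number $\eta>0$ and a small $R_0$. We claim that
\begin{equation}\label{eq_good}
c_1\sum_{l=1}^NE(2^{-l}R)\ge C_1E(R)-\eta
\end{equation}
for some $R=2^{-i}R_0$ with $0\le i\le i_0$, where $i_0$ does not depend on $j$.

Indeed, if \eqref{eq_good} fails at $R$, then $E(R)>\eta/C_1$, and $E(2^{-l}R)\le E(R)/2$ for some $l\in\{1,\dots,N\}$. Since $E(R_0)\le CR_0^{-2}$, this step can be repeated only a number of times bounded in terms of $\eta$ and $R_0$. The claim follows.

By \eqref{eq_int} and \eqref{eq_good},
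\begin{equation}\label{eq_final}
\mathcal F_N(t_0)\ge\kappa-\eta-\max_{0\le i\le i_0}\beta(2^{-i}R_0).
\end{equation}

\medskip\noindent\emph{Step 5: passage to the limit.}
Only finitely many scales occur in \eqref{eq_final}, so we can let $j\to\infty$. Use the first bound in \eqref{eq_beta}, and then let $\eta\to0$ and $N\to\infty$. We obtain
\[
\int\scal_{\tilde g(t_0)}\varphi_0\,d\vol_{\tilde g(t_0)}\ge(\kappa-CK)\int\varphi_0\,d\vol_{\tilde g(t_0)} .
\]
Since $\varphi_0$ and $t_0$ are arbitrary, $\scal_{\tilde g(t)}\ge-K'$ on $M\times(0,T]$ for some $K'\geq0$.

We now use \eqref{eq_final} a second time. For large $j$, smooth convergence gives $\scal\ge-K'-1$ along $g_j(t)$ for $4^{-i_0}R_0^2\le t\le t_0$. On this interval the maximum principle gives
\[
\varphi\le e^{(K'+1)t_0}\max\varphi(\cdot,t_0).
\]
This bound is independent of $R_0$, $\eta$ and $N$. By the second bound in \eqref{eq_beta},
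\[
\lim_{j\to\infty}\mathcal F_N(t_0)\ \ge\ \kappa-\eta-C(\varphi_0,t_0,K')\sup_{\rho\le R_0}\|\bar b_\rho\|_{L^1}.
\]
Let $R_0\to0$, using Step 1, and then $\eta\to0$ and $N\to\infty$. The $\varphi_0$-average of $\scal_{\tilde g(t_0)}$ is therefore at least $\kappa$ for every positive $\varphi_0$. Hence $\scal_{\tilde g(t_0)}\ge\kappa$.
\end{proof}

\begin{proof}[Proof (of Corollary \ref{coro_main})]
Part (1) is immediate. In part (2), $\tilde g(t)$ is a Ricci flow up to diffeomorphisms, and it has nonnegative scalar curvature. By the strong maximum principle, either the scalar curvature is positive everywhere at some time, which is excluded, or it vanishes identically. In the latter case $\partial_t\scal=\Delta\scal+2|\ric|^2$ gives $\ric=0$. So the metrics $\tilde g(t)$ are Ricci-flat and mutually isometric. They converge uniformly to $g$, and hence $(M,d_g)$ is isometric to each of them.

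Finally, a torus carries no metric of positive scalar curvature \cite{GL}, and its Ricci-flat metrics are flat by Bochner's theorem.
\end{proof}

\end{document}
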